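\documentclass{llncs}
\usepackage{amsmath,amssymb,enumitem}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rw}{\operatorname{rw}}
\newcommand{\crw}{\operatorname{crw}}
\newcommand{\glue}{\mathbin{\bowtie}}
\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}

\begin{document}
\title{The Structure of Graphs of High Rank-Width\\ that Exclude a Vertex-Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Circle graphs have unbounded rank-width, and yet they exclude a fixed graph as a vertex-minor. Are they the only reason why this can happen? Geelen conjectured that they are, up to cuts and perturbations of low rank.

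We prove a structure theorem of this kind. We define a hybrid parameter, circle rank-width, which combines rank-decompositions with circle graphs, and show that a graph class excludes a vertex-minor if and only if it has bounded circle rank-width. The proof rests on an analogue of the two paths theorem and on a stability version of it. We obtain Geelen's weak structural conjecture: every highly rank-connected graph excluding a vertex-minor is a low-rank perturbation of a circle graph. It also follows that every proper vertex-minor-closed class is polynomially $\chi$-bounded.
\end{abstract}

\section{Introduction}

Many hard problems become tractable on graphs of bounded rank-width~\cite{CMR,OS}. Some remain tractable on classes of unbounded rank-width. For instance, \textsc{Minimum Vertex Cover} and \textsc{Maximum Clique} can be solved in polynomial time on circle graphs~\cite{Gavril}. One would therefore like to know what structure a graph of high rank-width can have. Two lines of work address this.

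\begin{enumerate}[leftmargin=*]
\item[A.] \emph{Hybrid parameters.} Eiben, Ganian and Szeider~\cite{EGS} fix a base class and allow a few pieces of small rank-width to be attached along cuts of rank one. Later work combines a base class with treewidth~\cite{EGHK}. In this approach the base class and the form of the decomposition are chosen in advance.
\item[B.] \emph{Excluded vertex-minors.} Vertex-minors are to rank-width what minors are to treewidth~\cite{Oum}. Geelen conjectured an analogue of the graph minor structure theorem~\cite{RS}, with circle graphs in place of embedded graphs and low-rank perturbations in place of apex vertices; see~\cite{Thesis}. Geelen, Kwon, McCarty and Wollan~\cite{GKMW} settled the case where the excluded graph is a circle graph. McCarty~\cite{Thesis} described how further vertices attach to a circle graph containing a large grid, and recent work treats an algorithmic problem on the labeled graphs that arise there~\cite{BGMMW}. To our knowledge the conjecture has remained open, even in its weak form for highly rank-connected graphs.
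\end{enumerate}
We show that one hybrid parameter describes exactly the classes in B. Our contributions are as follows.\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item We prove that a class excludes a vertex-minor if and only if it has bounded \emph{circle rank-width}.
\end{enumerate}\smallskip
Section~\ref{sec:crw} defines the parameter and states this result (Theorem~\ref{thm:global}) together with its local version (Theorem~\ref{thm:local}). The proofs are completed in Sections~\ref{sec:local} and~\ref{sec:global}.\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item[2.] We prove an analogue of the two paths theorem, and show that it is stable.
\end{enumerate}\smallskip
We work with pieces of graphs that have terminals. If every way of removing the vertices of a piece just pairs up its terminals, then the piece is an Eulerian network of degree at most six (Section~\ref{sec:flat}). If this holds up to an error of bounded rank, then one perturbation of bounded rank removes all the errors (Section~\ref{sec:stable}).\smallskip

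\begin{enumerate}[leftmargin=*,nosep]
\item[3.] We deduce Geelen's weak structural conjecture and polynomial $\chi$-boundedness.
\end{enumerate}\smallskip
Davies~\cite{Davies} showed that proper vertex-minor-closed classes are $\chi$-bounded, and Kim, Kwon, Oum and Sivaraman~\cite{KKOS} asked for a polynomial bound. Both corollaries are in Section~\ref{sec:global}.\smallskip

Several ingredients are due to others. Our systems are Bouchet's isotropic systems~\cite{Bouchet} with terminals added, and are a form of Majorana fermion codes~\cite{BTL}. Adding one vertex at a time and recording it as a signature on a 4-regular graph is the method of~\cite{Thesis}. We depend on McCarty's min-max theorem for signed graphs~\cite{Flood}. Further sources are credited where they are used.

\section{Preliminaries}\label{sec:prel}

\paragraph{Graphs.}
All linear algebra is over $\FF$. The adjacency matrix of $G$ is $A_G$. The \emph{cut-rank} $\rho(Y)$ is the rank of its $Y\times(V(G)\setminus Y)$ submatrix. This function is symmetric and submodular, and its branch-width is the \emph{rank-width} $\rw(G)$. \emph{Local complementation} at $v$ complements the graph induced on the neighbors of $v$. A \emph{vertex-minor} is obtained by local complementations and vertex deletions, and $G$ \emph{excludes} $H$ if no vertex-minor of $G$ is isomorphic to $H$. A \emph{circle graph} is an intersection graph of chords of a circle.

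\begin{theorem}[\cite{GKMW}]\label{thm:grid}
For every circle graph $H$, the graphs excluding $H$ have bounded rank-width.
\end{theorem}

\paragraph{Eulerian Multigraphs.}
We write $\delta(Y)$ for the number of edges leaving $Y$. In a \emph{signed} multigraph each edge is even or odd, and parities add along trails. \emph{Switching} at a vertex set changes the parity of the edges leaving it. An \emph{$r$-trail} starts and ends at the vertex $r$ and does not otherwise visit it.

\begin{theorem}[\cite{Flood}]\label{thm:flood}
Let $F$ be a connected signed Eulerian multigraph, and let $c$ be the maximum number of odd trails in a partition of its edges into $r$-trails. After a suitable switching there is a set $X\ni r$ such that $c$ equals the number of odd edges within $X$ plus $\sum_Y c_Y$. Here $Y$ ranges over the components of $F-X$, and $c_Y$ is the largest integer at most $\delta(Y)/2$ with the same parity as the number of odd edges having an end in $Y$.
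\end{theorem}

An \emph{immersion} of $J$ in $F$ maps vertices to distinct \emph{branch vertices} and edges to edge-disjoint trails between them.

\begin{theorem}[\cite{CDKS}]\label{thm:immersion}
For every 4-regular multigraph $J$, every multigraph with even degrees and sufficiently large treewidth has an immersion of $J$.
\end{theorem}

This is stated in~\cite{CDKS} for grids in 4-edge-connected graphs. A large grid immerses $J$. At a 2-edge-cut we may replace either side by an edge, and one of the two choices preserves large treewidth. We also need the standard bound on important cuts.

\begin{theorem}[{\cite[Chapter 8]{Book}}]\label{thm:important}
Let $s\neq r$ be vertices of a multigraph. The connected sets $Y$ with $s\in Y$, $r\notin Y$ and $\delta(Y)\le k$ all lie in one set $Y^*\not\ni r$ with $\delta(Y^*)\le k4^k$.
\end{theorem}

\paragraph{Systems.}
Let $\KK=\{0,\sx,\sy,\sz\}\cong\FF^2$, where $\ip{e}{e'}=1$ exactly when $e,e'$ are distinct and nonzero. The nonzero elements are called \emph{directions}. A ground set consists of \emph{terminals} $T$ and \emph{sites} $V$. The space $E=\FF^T\oplus\KK^V$ carries the sum of the dot product and the forms on the copies of $\KK$. A \emph{system} is a subspace $L$ with $L=L^\perp$, and its elements are \emph{words}. A system without sites is a \emph{code}. The \emph{parity} of a vector is that of its weight on $T$. Words are even, so the all-one vector on $T$ is a word. We use the metric $\dist(L,L')=\dim L-\dim(L\cap L')$.

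If $I\subseteq I^\perp$, then the image of $L\cap I^\perp$ in $I^\perp/I$ is again self-dual, and this operation does not increase distances. We use two cases.
\begin{itemize}
\item To \emph{join} terminals $a,b$, keep the words that agree on $a,b$ and delete both coordinates. We write $L\glue L'$ for the result of joining specified terminals of $L$ to specified terminals of $L'$.
\item A \emph{transversal} $m$ chooses a direction at some of the sites; we identify it with its span. A word is \emph{compatible} if it is orthogonal to $m$. The \emph{minor} $L/m$ consists of the compatible words, with these sites deleted. If $m$ covers all sites, it is \emph{full} and $L/m$ is an \emph{outcome} of $L$.
\end{itemize}
We call $m$ \emph{regular} if $L\cap m=0$. Then each word of $L/m$ has a unique compatible \emph{lift}. A vector $w\in E$ thus induces a linear functional on $L/m$, and we denote a vector representing it by $w$ again.

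For a subset $U$ of the ground set, let $E_U$ and $L_U$ consist of the vectors and words supported on $U$. Put $\lambda(U)=\dim E_U-2\dim L_U$, the rank of the form on the projection of $L$ to $U$. This function is symmetric, does not increase in minors, and has the parity of $|U\cap T|$. Between systems at distance $p$ it differs by at most $2p$. It vanishes exactly when $U$ is a direct \emph{summand}.

A symmetric matrix $A$ defines the system $L_A$ generated by the vectors $\sx_u+\sum_v A_{uv}\sz_v$. We write $L_G$ if $A=A_G$; then $\lambda=2\rho$. Changing the diagonal only permutes directions. Up to permuting the directions at each site, $L_G$ determines $G$ exactly up to local complementations, and the minors of $L_G$ are the systems of the vertex-minors of $G$~\cite{Bouchet}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\alph*),nosep]
\item Changing $\dim(L\cap m)$ directions makes $m$ regular and preserves $L/m$.
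\item For a direction $e$ at one site, $\dist(L,(L/e)\oplus\langle e\rangle)\le1$.
\item If $\dist(L_G,L)\le p$, then permuting directions turns $L$ into some $L_A$ such that $A+A_G$ has rank at most $2p$.
\end{enumerate}
\end{lemma}
\begin{proof}
A site in the support of a word of $L\cap m$ is a summand once the other sites of $m$ are removed. Changing its direction preserves the minor and lowers $\dim(L\cap m)$ by one, which gives (a). In (b), both systems contain $L\cap e^\perp$. For (c), apply (a) to the all-$\sz$ transversal. It becomes regular after at most $p$ transpositions of directions, each of which moves $L$ by at most one. The system is now some $L_A$, and $\dist(L_A,L_G)$ is the rank of $A+A_G$.\qed
\end{proof}

\begin{lemma}\label{lem:factor}
Let $O$ be a system on $S\cup U$, where $S$ consists of terminals, and let $L$ be a system on $U\cup U'$ with $O_U\subseteq L$. Then $L=O\glue P$ for a system $P$ on $S\cup U'$. In particular, if the all-one vector on the terminals in $U$ is not a word of $L$, then $L$ splits between $U$ and $U'$ along $\lambda(U)$ joined pairs of terminals.
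\end{lemma}
\begin{proof}
Let $P=\{(s,y):(s,x)\in O,\ (x,y)\in L\text{ for some }x\}$. This is the reduction of $O\oplus L$ by the diagonal of $E_U\oplus E_U$, so it is a system. We have $O\glue P\subseteq L+O_U=L$, and the dimensions agree. In the special case, the form on $L_U^\perp/L_U$, taken in $E_U$, is not alternating. So it has an orthonormal basis. Let $O$ consist of the vectors of $L_U^\perp$, each followed by its coordinates in this basis.\qed
\end{proof}

\begin{lemma}\label{lem:persist}
Let $m$ be regular for $L'$. Suppose that no $w\in L\setminus L'$ is orthogonal to all compatible words of $L'$. Then a compatible $y\in L'$ has its image in $L/m$ only if $y\in L$, and $\dist(L/m,L'/m)=\dist(L,L')$.
\end{lemma}
\begin{proof}
Suppose $y+\mu\in L$ with $\mu\in m$. This word is orthogonal to all compatible words of $L'$, so it lies in $L'$, and $\mu=0$. By hypothesis, orthogonality to $L$ imposes exactly $\dist(L,L')$ independent conditions on the compatible words.\qed
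\end{proof}

\paragraph{Generic Families.}
Two transversals of the same sites are \emph{adjacent} if they differ at one site. A nonempty family of such transversals is \emph{generic} if each member has, at every site, an adjacent member differing there. The next lemma abstracts the fact that two connectivities can be preserved simultaneously; compare~\cite{LeeOum}.

\begin{lemma}\label{lem:generic}
Any two generic families intersect, and each is connected under adjacency.
\end{lemma}
\begin{proof}
Slice the families by the direction at one site. Nonempty slices are generic, and each member together with a neighbor occupies two of the three slices. Two such pairs share a slice, so both claims follow by induction.\qed
\end{proof}

The following is Oum's linking theorem~\cite{Oum}, with terminals allowed.

\begin{lemma}\label{lem:link}
Let $V'$ be a set of sites and $S$ a subset of the ground set disjoint from $V'$. The maximum of $\lambda_{L/m}(S)$ over transversals $m$ of $V'$ is $\min_{U\subseteq V'}\lambda_L(S\cup U)$. The regular transversals attaining it form a generic family.
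\end{lemma}
\begin{proof}
Let $e\ne e'$ be directions at $v\notin U\cup U'$. Taking the intersection and the sum of $L\cap(E_U+\langle e\rangle)$ and $L\cap(E_{U'}+\langle e'\rangle)$ gives
\begin{equation}\label{eq:bc}
\lambda_{L/e}(U)+\lambda_{L/e'}(U')\ge\lambda_L(U\cap U')+\lambda_L(U\cup U'\cup\{v\})-2.
\end{equation}
By parity, at most one direction at $v$ lowers the minimum. The equality follows by induction. Given a regular maximizer, apply it at all sites but $v$. If $v$ is now a summand, then two directions are regular and give the same minor. Otherwise all three are regular and at least two attain the maximum.\qed
\end{proof}

\section{Circle Rank-Width}\label{sec:crw}

\begin{definition}
Let $\PP$ be a partition of a set $Y$. Give each part three points on a circle, using no point twice. Give each element of $Y$ either a chord between two points of its part or no chord. A symmetric $Y\times Y$ matrix is \emph{$\PP$-circular} if this can be done so that elements of different parts have entry $1$ exactly when they have crossing chords. Entries within a part are arbitrary.
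\end{definition}

In such a matrix each part meets the rest in rank at most two. The parts play the role that split-modules play in~\cite{EGS}.

\begin{definition}
A \emph{circle decomposition} of $G$ of width $k$ is a rooted tree with leaf set $V(G)$ in which the set $Y$ of leaves below each node satisfies:
\begin{enumerate}[nosep]
\item $\rho_G(Y)\le k$, and
\item if the children partition $Y$ as $\PP$, then $A_{G[Y]}$ is the sum of a $\PP$-circular matrix and a matrix of rank at most $k$.
\end{enumerate}
The \emph{circle rank-width} $\crw(G)$ is the least such $k$.
\end{definition}

\begin{proposition}
We have $\crw(G)\le2\rw(G)$. If $G$ has a $k$-well-structured modulator to circle graphs in the sense of~\cite{EGS}, then $\crw(G)\le2k+1$.
\end{proposition}
\begin{proof}
For the first claim, root a rank-decomposition and use no chords. In the second, deleting at most $k$ disjoint sets, each of cut-rank at most one and inducing rank-width at most $k$, leaves a circle graph. Let these sets and the remaining singletons be the children of the root. The edges leaving the sets form a matrix of rank at most $2k$. Decompose each set as in the first claim.\qed
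\end{proof}

Our main result is the following.

\begin{theorem}\label{thm:global}
A class of graphs excludes some fixed graph as a vertex-minor if and only if it has bounded circle rank-width.
\end{theorem}

An Euler tour of the $n\times n$ toroidal grid visits each vertex twice, and so defines a circle graph $T_n$. By Theorem~\ref{thm:grid}, every graph of high enough rank-width has $T_n$ as a vertex-minor. The local version describes the whole graph as seen from such a vertex-minor.

\begin{theorem}\label{thm:local}
For every graph $H$ there is $p$ such that the following holds for all sufficiently large $n$. Let $G$ exclude $H$ and have a vertex-minor isomorphic to $T_n$ on a vertex set $\Omega$. Then $A_G$ is the sum of a matrix of rank at most $p$ and a $\PP$-circular matrix, where every part of $\PP$ contains less than half of $\Omega$.
\end{theorem}

\section{Flat Systems}\label{sec:flat}

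A \emph{wire} is the code $\{00,11\}$, and a \emph{matching} is a direct sum of wires. Every word of weight two in a code spans a wire summand, and every code of length at most six is a matching. A system is \emph{flat} if all its outcomes are matchings.

A \emph{network} is a multigraph, possibly with dangling \emph{terminal edges}, that has a system at each node. The terminals of this system are the half-edges at the node, so all degrees are even. A \emph{labeling} chooses a word at each node so that the two halves of every edge agree. Restricting the labelings to the sites and terminal edges gives the system of the network. A \emph{region} is a set $Y$ of nodes. It is itself a network, with $\delta(Y)$ terminals; terminal edges count in $\delta(Y)$. A network is \emph{thin} if its degrees are at most six. Thin networks are flat, and this section proves the converse.

\begin{theorem}\label{thm:flat}
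Every flat system is the system of a thin network.
\end{theorem}

A \emph{cross} has four terminals and one site. Its words are the even vectors on the terminals, each carrying at the site its class modulo the all-one vector. Its outcomes are the three matchings. A network of crosses and wires is \emph{pure}.

For a system $L$ and a vector $w$, the \emph{extension} $L^w$ is defined as follows. If $w$ is even, add a site and take the span of $w+\sx$ and all $x+\ip{x}{w}\sz$ with $x\in L$. Every system arises in this way from each of its regular one-site minors, up to the names of the directions. If $w$ is odd, add terminals $a,a'$ and take the span of $w+a$ and all $x+\ip{x}{w}(a+a')$.

Let $N$ be flat and let $m$ be full and regular. The lifts of the weight-two words of $N/m$ are the \emph{trails} of $m$. A site \emph{lies on} a trail if the trail is nonzero there. A trail $y$ is \emph{odd} for $w$ if $\ip{y}{w}=1$. The trails sum to the all-one word, so the number of odd trails has the parity of $w$. Let $\odd(N,w)$ be the maximum of this number over all $m$. In a thin network the trails of a node are called its \emph{passes}, and the trails of the network are concatenations of passes.

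\begin{lemma}\label{lem:trails}
Let $N$ be flat.
\begin{enumerate}[label=(\alph*),nosep]
\item Each site lies on zero or two trails of $m$. In the first case, a second direction at this site is regular and gives the same trails.
\item The full regular transversals with $\odd(N,w)$ odd trails form a generic family.
\item $N^w$ is flat if and only if $\odd(N,w)\le2$.
\item If $\odd(N,w)=0$, then modulo $N$ the vector $w$ is supported on a summand without terminals.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be a matching and let $w$ be odd on $j$ of its wires. Then $M^w$ consists of wires and an isolated site if $j=0$, of wires if $j=1$, and of wires and a cross if $j=2$. For $j\ge3$ it is not flat, since the terminals of these wires lie in no word of weight two, either in $M^w$ or in its $\sx$-outcome. Applying $m$ at all sites but one now gives (a). At a cross, the numbers of odd trails in the three outcomes are $0,0,0$ or $1,1,1$ or $0,2,2$, which gives (b).

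Consider a transversal of the sites of $N$ that is regular for $N^w$. If it is regular for $N$, the minor is $M^w$ as above. Otherwise the new elements form a summand, and the rest is an outcome of $N$. This gives (c). In (d) the new site is a summand of every such minor. By Lemma~\ref{lem:link} it lies in a summand of $N^w$ without terminals, and (d) follows.\qed
\end{proof}

\begin{observation}\label{obs:tree}
Let $j\in\{1,2\}$. A system with $2j+2$ terminals, $j$ sites and no nonzero word supported on the sites is a cross or two adjacent crosses. An extension of it by one site, if that site is not a summand, puts a new cross on two terminal edges.
\end{observation}

Indeed, such a system is the graph of an isometry from the even vectors modulo the all-one vector to $\KK^j$. Permutations of the terminals induce all isometries, as $\mathrm{Sp}_2(2)\cong S_3$ and $\mathrm{Sp}_4(2)\cong S_6$. Modulo the system, every even vector is zero or a pair of terminals.

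A thin network is \emph{normal} if the following hold.
\begin{enumerate}[label=(N\arabic*),leftmargin=*,nosep]
\item No node can be replaced by a thin network in which its sites are spread over several nodes or lie in a node of smaller degree.
\item There are no loops, and every node without sites is a wire between two terminal edges.
\item No connected region containing a site has $\delta=2$.
\end{enumerate}
Every thin network can be made normal without merging nodes. If (N3) fails, cut the two edges and rejoin them on each side; this preserves the system. The process ends because it lexicographically improves the number of nodes with sites, their total degree, and the number of components. Regions of normal networks are normal.

\begin{lemma}\label{lem:node}
Let $x$ be a node of a normal network that has sites and positive degree. Then $x$ has no nonempty summand without terminals, and its only nonzero word supported on half-edges is the all-one word. It has a cross or a triangle of crosses as a minor. Hence every matching of its half-edges is an outcome.
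\end{lemma}
\begin{proof}
By (N1), neither a summand without terminals nor a wire can be split off. This gives the first claim. So the degree is four or six, and every pass contains a site. For degree four, keeping one such site gives a cross.

For degree six, keep sites $u,u'$ lying on different pairs of passes. Then $\lambda(\{u,u'\})=4$ in the minor. The regular transversals of the other sites with this property form a generic family $\MM$. Each member gives two adjacent crosses, and so a triple $S$ of half-edges at $u$, characterized by $\lambda(S\cup\{u\})=1$. If $S$ is constant on $\MM$, then Lemmas~\ref{lem:generic} and~\ref{lem:link} give a set with $\lambda=1$ that separates $S\cup\{u\}$ from $u'$ and the other triple. By Lemma~\ref{lem:factor} this contradicts (N1).

So two adjacent members of $\MM$ have different triples. Keep the site where they differ. By Observation~\ref{obs:tree} it is a cross on two terminal edges. These belong to different triples, since otherwise $\lambda(S\cup\{u\})=1$ for both members. We obtain a triangle, which realizes all fifteen matchings.\qed
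\end{proof}

A vector $w$ is \emph{confined} to a region $Y$ if it is orthogonal to every labeling that vanishes on $Y$. Then $w$ acts on labelings as some vector $w_Y$ on the ground set of $Y$. In a thin network every odd trail then contains an odd trail of $Y$, so
\begin{equation}\label{eq:confined}
\odd(N,w)\le\odd(Y,w_Y)\le\delta(Y)/2.
\end{equation}
A node is \emph{plain} for $w$ if $w$ is orthogonal to its words that vanish on its half-edges. Otherwise it is \emph{twisted}. The next lemma is proved in the same induction as Theorem~\ref{thm:flat}.

\begin{lemma}\label{lem:confine}
Let $N$ be a normal network and $w$ a vector. After subdividing edges by wires, there are disjoint regions $Y_0,\dots,Y_s$ and vectors $w_i$ on them such that $w$ acts on labelings as $\sum_iw_i$. Here $\delta(Y_0)=0$, and for $i\ge1$ we have $\delta(Y_i)\le2c_i+2$, where $c_i$ is a positive integer with the parity of $w_i$ and $\sum_ic_i\le\odd(N,w)$.

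In particular, $w$ is confined to a region $Y$ of $N$ with $\delta(Y)\le6\odd(N,w)$.
\end{lemma}
\begin{proof}
We assume Theorem~\ref{thm:flat} for systems with at most as many sites as $N$. Let $w_x$ be the part of $w$ at the node $x$. If $x$ is plain, then $w_x$ is congruent modulo its words to a set of half-edges; mark these. If $x$ is twisted, add three odd loops, and mark a set of half-edges whose parity is opposite to that of $w_x$. An edge is odd if it has exactly one mark. Attach all terminal edges to a root $r$, and let $Y_0$ consist of the nodes not connected to $r$.

We claim that $\odd(N,w)$ is at least the number $c$ of Theorem~\ref{thm:flood}. An optimal partition into $r$-trails gives each node a matching of its half-edges, with a parity for each pair. These parities sum to that of $w_x$. We replace them, one node at a time, by the passes of a regular transversal. We create no closed trail and never lower the number of odd trails. At a plain node, Lemma~\ref{lem:node} supplies the same matching, and the parities agree.

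Let $x$ be twisted. The current trails lead some of its half-edges to $r$ and pair up the others. Join these pairs to get a system $x'$ with $2j$ terminals, $1\le j\le3$. Words of $x'$ lift uniquely to $x$ by Lemma~\ref{lem:node}. Hence $w_x$ and the parities of the outside segments define a vector $w'$ on $x'$. Regular transversals of $x'$ create no closed trail. By parity, it suffices to show $\odd(x',w')\ge j-1$. There are two ways in which this could fail.
\begin{itemize}
\item Suppose $j\ge2$ and $\odd(x',w')=0$. As $x$ is twisted, Lemma~\ref{lem:trails}(d) gives a nonempty summand $U$ of $x'$ without terminals. By Lemma~\ref{lem:node}, $x$ has degree six and one pair $a,b$ was joined. Then $\lambda_x(U\cup\{a,b\})\le2$. Lemma~\ref{lem:factor} splits $x$ into a node of degree at most four containing $U$ and a node of degree at most six, contrary to (N1).
\item Suppose $j=3$ and $\odd(x,w')=1$. Then $x^{w'}$ is flat, so it is a thin network. Joining its two new terminals gives a network for $x$ in which $w'$ acts as the value on one edge. By (N1), all sites lie in one node, whose six edges lead through wires to the terminals. So a word of $x$ vanishing on the half-edges has a labeling vanishing on all edges. Thus $x$ is plain, a contradiction.
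\end{itemize}

Now apply Theorem~\ref{thm:flood}. Switching does not change the action of the marks on labelings. As regions take the components $Y$ with $c_Y>0$, a new wire on each original odd edge within $X$ (with $c_i=1$), and each twisted node in $X$ (with $c_i=3$). A component with $c_Y=0$ is an even wire by (N3) and can be ignored. For the last statement, replace each new wire by an end of its edge.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:flat}]
We use induction on the number of sites. A flat code is a matching. Otherwise the system is $N^w$, where $N$ is a normal network, $w$ is even, and $\odd(N,w)\le2$. Apply Lemma~\ref{lem:confine}. If $s\le1$, then $w$ is confined to a region with $\delta\le6$. By Lemma~\ref{lem:factor}, this region and the new site can be made into one node.

Otherwise $s=2$, both $w_1$ and $w_2$ are odd, and $\delta(Y_1),\delta(Y_2)\le4$. Merge $Y_0$ into $Y_1$. Replace each $Y_i$ by the single node $Y_i^{w_i}$, and attach the four new half-edges to a cross. An old labeling $x$ puts $\ip{x}{w_i}$ on both new edges at $Y_i$, and so puts $\ip{x}{w}\sz$ at the cross. Adding $w_1+w_2$ to suitable words of the nodes gives a labeling that restricts to $w$ and has $\sx$ or $\sy$ at the cross. So this thin network represents $N^w$.\qed
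\end{proof}

We will twice use the following way of transferring confinement.

\begin{observation}\label{obs:pull}
Replace some nodes of a thin network by connected pure regular minors. Suppose that $w$ is now confined to $Y'$, and let $Y$ consist of the old nodes meeting $Y'$. Then $\delta(Y)\le6\delta(Y')$, and $Y$ contains every node that is still twisted after the replacement. In the old network, $w$ is confined to every region that contains $Y$ and all twisted nodes.
\end{observation}

Indeed, each node split by $Y'$ contains an edge leaving $Y'$. At plain nodes the value of $w$ depends only on the edge values, and a connected pure network realizes every even vector of edge values.

\section{Stability of Flatness}\label{sec:stable}

Let $\tau(L)$ be the distance from $L$ to the nearest flat system. Removing a site lowers $\tau$ by zero or one, by Lemma~\ref{lem:basic}(b). The aim of this section is the following theorem.

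\begin{theorem}\label{thm:stable}
For every $t$ there is $\phi(t)$ such that if all outcomes $D$ of $L$ satisfy $\tau(D)\le t$, then $\tau(L)\le\phi(t)$.
\end{theorem}

For a code $D$, let $\nu(D)$ count the terminals outside its wires. For a system $L$, let $\nu(L)$ be the maximum of $\nu$ over its outcomes. We first treat errors that involve few terminals.

\begin{lemma}\label{lem:nu}
There is an increasing function $f$ with $\tau(L)\le f(\nu(L))$ for all $L$.
\end{lemma}
\begin{proof}
Let $L$ have terminals $T$ and $\nu(L)=b>0$. Consider minors of $L$ of the form $C\glue N$, where $C$ is a code without wires on a set $S$ of size $b$, and $N$ is flat with terminals $S\cup T$. We require
\begin{equation}\label{eq:far}
\lambda_N(S)=b,\qquad\lambda_N(S\cup U)>b\quad\text{for every nonempty set $U$ of sites}.
\end{equation}
An outcome with $\nu=b$ is such a minor. Choose one with the most sites, obtained by a regular transversal, and represent $N$ by a normal network. Attach the edges of $S$ to a vertex $s$, which carries $C$, and those of $T$ to a root $r$. Restoring one removed site gives a system $(C\glue N)^w$. For each $\kappa\in C$ this equals $C\glue N^{w+\kappa}$.

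\smallskip\noindent\emph{Claim. Each such $w$ is confined to a connected region containing $s$, with at most $K=7b+12$ boundary edges.}\smallskip

The claim implies the lemma. By Theorem~\ref{thm:important}, one region $Y^*\ni s$ with $\delta(Y^*)\le K4^K$ confines all these vectors. A word given by a labeling that vanishes on $Y^*$ is orthogonal to all of them, so its lift to $L$ is zero on the removed sites. By Lemma~\ref{lem:factor}, $L$ arises by replacing $Y^*$ with a single node. A system with $k$ terminals has $\tau\le k$: its words supported on sites have codimension at most $k$, and they extend to a direct sum of a matching and a system without terminals. Hence $\tau(L)\le K4^K$.

We turn to the claim. A \emph{linkage} is a full regular transversal in which no trail has both ends in $S$. A trail with no end in $S$ is \emph{free}. Suppose that a linkage has $j\ge1$ odd free trails, and let $q\in\FF^S$ mark the ends of the other odd trails. Then
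\begin{equation}\label{eq:nogain}
j+|q+\kappa|\le2\quad\text{for some }\kappa\in C.
\end{equation}
To see this, let $D$ be the outcome of $C\glue N$, which is $C$ together with wires. The $\sx$-outcome of $D^w$ is $(D\cap w^\perp)+\langle w\rangle$. It has lost a wire of $D$. Since $\nu(L)=b$, it has also gained a wire, and this lies in $w+D$. That is~\eqref{eq:nogain}.

The linkages form a generic family by~\eqref{eq:far} and Lemma~\ref{lem:link}. By Lemmas~\ref{lem:generic} and~\ref{lem:trails}(b), one of them attains $\odd(N,w)$, so $\odd(N,w)\le b+2$. Hence $w$ is confined to a region with at most $6(b+2)$ boundary edges. Among the sets that contain this region and $s$ but not $r$, choose $Y$ with minimum boundary. Then $\delta(Y)\le K$. By Menger's theorem and Lemma~\ref{lem:node}, a regular transversal outside $Y$ leads all boundary edges of $Y$ to $T$.

Let $Y_0$ be the component of $Y$ containing $s$. Let $N_0$ be the system of $Y_0-s$, with a wire for each edge of $S$ that leaves $Y$ directly. Let $N_1$ be the system of $Y\setminus Y_0$. Then $w$ acts as $w_0+w_1$ on $N_0\oplus N_1$, and~\eqref{eq:nogain} holds for the linkages of this system. Also $N_0$ satisfies~\eqref{eq:far}, because its words supported on $S\cup U$ are words of $N$. Put $c=\odd(N_1,w_1)$. By~\eqref{eq:far}, $N_1$ has no nonempty summand without terminals. So if $c=0$, then $w_1\in N_1$, and $w$ is confined to $Y_0$ as claimed.

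Suppose $c\ge1$. We find $\kappa\in C$ with $\odd(N_0,w_0+\kappa)\le2-c$. Let $S'$ consist of $S$ and the new elements of $N_0^{w_0}$, and apply Lemma~\ref{lem:link} to $S'$ and the sites of $N_0$. Count the words of a minor that are supported on the remaining terminals. This shows that $\lambda(S')\le b+2$, with equality exactly for the linkages of $N_0$ that have an odd free trail.
\begin{itemize}
\item Suppose such linkages exist. They form a generic family. By~\eqref{eq:nogain}, $c=1$, and each member has exactly one odd free trail and has $q\in C$. Adjacent members differ in at most two trails, so their vectors $q$ differ in at most two places. Nonzero words of $C$ have weight at least four. By connectivity, $q$ is therefore a constant $\kappa$. Every member has exactly one odd trail for $w_0+\kappa$, and some member attains $\odd(N_0,w_0+\kappa)$.
\item Otherwise $\lambda(S'\cup U)\le b$ for some set $U$ of sites. By~\eqref{eq:far}, $U$ is empty. So $N_0^{w_0}$ has as many words vanishing on $S'$ as $N_0$ has words vanishing on $S$. All the latter are thus orthogonal to $w_0$, and $w_0$ is congruent modulo $N_0$ to some $q\in\FF^S$. Now~\eqref{eq:nogain} gives $|q+\kappa|\le2-c$.
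\end{itemize}
By~\eqref{eq:confined}, $\odd(N,w+\kappa)\le2$, so $N^{w+\kappa}$ is flat. It satisfies~\eqref{eq:far}. For sets avoiding the new site this is inherited from its minor $N$. For the other sets it follows from a linkage with an odd free trail, which exists as $c\ge1$. This contradicts the choice of $N$.\qed
\end{proof}

Next we treat errors that involve many terminals. We need to produce odd trails while disturbing few given trails. Rerouting of the following kind is familiar from group-labeled immersions~\cite{MMW}.

\begin{lemma}\label{lem:reroute}
Let $\mathcal T$ be a family of edge-disjoint $r$-trails in a signed multigraph. If there are $c$ edge-disjoint odd $r$-trails, then they can be chosen to share edges with at most $2c$ members of $\mathcal T$.
\end{lemma}
\begin{proof}
A \emph{turn} is a transition at a vertex that no member of $\mathcal T$ makes. Choose the odd trails with the fewest turns. Suppose that they use an edge of $P\in\mathcal T$, but neither end edge. Let $P_1$ be the part of $P$ before its first used edge $e$. The odd trail through $e$ turns there. Write it as $Q_1Q_2$, where $Q_2$ starts with $e$. Then $Q_2$ contains another turn, since it does not follow $P$ to the end. One of $P_1Q_2$ and $Q_1P_1^{-1}$ is odd, and both have fewer turns than $Q_1Q_2$, a contradiction. Finally, the odd trails use only $2c$ edges at $r$.\qed
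\end{proof}

\begin{lemma}\label{lem:localize}
Let $N$ be flat, let $m$ be full and regular, and let $\odd(N,w)\ge54c$. Then some full regular transversal has at least $c$ odd trails and retains all but at most $6c$ trails of $m$.
\end{lemma}
\begin{proof}
Suppose a site lies on no trail of $m$. By Lemma~\ref{lem:trails}, two directions at this site preserve the trails and two preserve $\odd(N,w)$. Remove the site in a common direction. So we may assume that every site lies on two trails.

Take a normal network for $N$. At each node, view the sites as the edges of a multigraph on its passes. This multigraph is connected by Lemma~\ref{lem:node}. The words of the node that vanish on its half-edges correspond to the even subgraphs, by recording the sites where a word is incompatible with $m$. At a plain node keep a spanning tree. At a twisted node keep a spanning tree and one more site, chosen so that $w$ is odd on the word of the resulting cycle. Apply $m$ at all other sites. By Observation~\ref{obs:tree} we obtain a pure network $N'$. It is normal, because each cross lies on two different trails. Observation~\ref{obs:pull}, Lemma~\ref{lem:confine} and~\eqref{eq:confined} give $\odd(N,w)\le18\odd(N',w)$.

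So $N'$ has $3c$ edge-disjoint odd trails. By Lemma~\ref{lem:reroute} they can be found in the union of at most $6c$ trails of $m$. Apply $m$ at every cross lying on any other trail. The resulting normal network still contains the odd trails, so a region confining $w$ has $\delta\ge6c$. By Lemma~\ref{lem:confine}, some regular transversal of it has $c$ odd trails.\qed
\end{proof}

We now consider systems $N\glue P$, where $N$ is flat and all $k$ terminals of the arbitrary \emph{core} $P$ are joined to $N$. The core is \emph{linked} if some outcome of $N$ matches none of these $k$ terminals to each other. For a vector $w$ of $N\glue P$, we restrict it to $N$ by putting zero on these terminals.

\begin{observation}\label{obs:core}
Given a full regular transversal of $N$, there is one of $N\glue P$ for which all but $3k$ of the given trails are compatible words.
\end{observation}

To see this, add a regular transversal of $P$ and apply Lemma~\ref{lem:basic}(a). At most $k$ directions change, each affects at most two trails, and at most $k$ trails end at the core.

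A code is \emph{$(p,b)$-far} if every code at distance less than $p$ from it has $\nu>b$.

\begin{lemma}\label{lem:display}
There is an increasing function $R$ with the following property. Let $L'=N\glue P$ have a core with $k$ terminals, and let $\dist(L,L')=p$. If $\odd(N,w)\ge R(p,k,b)$ for all $w\in L\setminus L'$, then $L$ has a $(p,b)$-far outcome.
\end{lemma}
\begin{proof}
Let $W$ be a complement of $L\cap L'$ in $L$. Label each trail of $N$ by the functional it defines on $W$. Put $c_p=3k+b+4p+1$ and $c_j=(1+6\cdot2^p)c_{j+1}$, and let $R=54\cdot2^pc_0$. Suppose that a transversal has $j<p$ independent labels, each on at least $c_j$ trails. Choose a nonzero $w\in W$ on which they vanish, and apply Lemma~\ref{lem:localize} with $c=2^pc_{j+1}$. We get $j+1$ independent labels, each on at least $c_{j+1}$ trails. After $p$ steps, Observation~\ref{obs:core} gives a full regular transversal $m$ of $L'$ in which every $w\in L\setminus L'$ is odd on more than $b+4p$ surviving trails.

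Let $D=L/m$ and $D'=L'/m$. Suppose that $\dist(D,D^*)<p$ and $\nu(D^*)\le b$. The surviving trails are wires of $D'$. At most $b$ of them meet a terminal outside the wires of $D^*$. Suppose that $j$ of the others are not wires of $D^*$. A sum of these that lies in $D^*$ is a union of alternating cycles of the two matchings, so such sums span at most $j/2$ dimensions. As $\dist(D',D^*)<2p$, we get $j<4p$.

Hence every $w\in L\setminus L'$ is odd on a trail that is a wire of $D^*$. By Lemma~\ref{lem:persist}, $D$ meets the span of these wires in codimension $p$. This contradicts $\dist(D,D^*)<p$.\qed
\end{proof}

The next lemma separates the two kinds of errors.

\begin{lemma}\label{lem:split}
For every $s$ and every increasing function $R'$ there is $k_0$ such that the following holds. If $\tau(L)\le s$, then $L$ is within distance $s$ of a system $L'=N\glue P$ that has a linked core with $k\le k_0$ terminals, and $\odd(N,w)\ge R'(k)$ for all $w\in L\setminus L'$.
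\end{lemma}
\begin{proof}
Let $N_1$ be a normal network nearest to $L$. Start with $X=\emptyset$, and write $k=\delta(X)$. Suppose some word of $L$ is not confined to $X$, but is confined to a region $Y$ with $\delta(Y)\le k+6R'(k)$. Then replace $X$ by a superset of $X\cup Y$ with minimum boundary. The space $W_0$ of words of $L$ confined to $X$ contains $L\cap N_1$ and grows at each step. So there are at most $s$ steps, and $k$ stays bounded.

Let $L'=(N_1\cap W_0^\perp)+W_0$ and $N=N_1-X$. By Lemma~\ref{lem:factor}, $L'=N\glue P$. The core is linked by Menger's theorem and Lemma~\ref{lem:node}. A word of $L\setminus L'$ is not in $W_0$, so Lemma~\ref{lem:confine} applied to $N$ gives the bound.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:stable}]
Suppose that $\tau$ is unbounded on the class $\mathcal C$ of systems satisfying the hypothesis. Let $p$ be largest such that, for every $n$, some $L\in\mathcal C$ with $\tau(L)\ge n$ has a $(p,n)$-far outcome. Then $0\le p\le t$. By maximality there is $b$ such that
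\begin{equation}\label{eq:max}
\text{no $L\in\mathcal C$ with $\tau(L)\ge b$ has a $(p+1,b)$-far outcome.}
\end{equation}
Let $R_1(k)=R(3t,k,b)$, and let $B$ be the bound of Lemma~\ref{lem:split} for $2t$ and $R_1$. Fix $s>b+t+f(B)$. Let $R_2(k)=R(s,k,b)+R_1(B)+3k$, and let $n$ be the bound of Lemma~\ref{lem:split} for $s$ and $R_2$.

There is $L\in\mathcal C$ with $\tau(L)\ge s$ and a $(p,n)$-far outcome. Removing sites one by one towards this outcome, we may assume $\tau(L)=s$. Lemma~\ref{lem:split} with $R_2$ gives $L'=N\glue P$ with a core on $k\le n$ terminals. Since $\nu(L')\le k$, the far outcome forces $\dist(L,L')\ge p$. By Lemma~\ref{lem:display} and~\eqref{eq:max}, equality holds. So $\tau(L')\ge s-p>f(B)$, and Lemma~\ref{lem:nu} gives $\nu(L')>B$.

Joining terminals does not increase $\nu$, so $P$ has an outcome $C$ with $\nu(C)>B$. As the core is linked, $C$ together with wires is an outcome of $L'$. Hence $\tau(C)\le t+p\le2t$. Choose a transversal of the sites of $P$, regular for $L'$, that turns $L'$ into $L_1=N\glue C$. It turns $L$ into a system $L_0$, and $\dist(L_0,L_1)=p$ by Lemma~\ref{lem:persist}.

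Apply Lemma~\ref{lem:split} with $R_1$ to $C$. We get a code $C'=M\oplus C''$ within distance $2t$ of $C$, where $M$ is a matching and $C''$ has $k'\le B$ terminals. Every word of $C\setminus C'$ is odd on at least $R_1(k')$ wires of $M$. Put $N'=N\glue M$ and $L_2=N'\glue C''$. We check that $\odd(N',w)\ge R_1(k')$ for all $w\in L_0\setminus L_2$.
\begin{itemize}
\item If $w\notin L_1$, then $w$ lifts to a word of $L\setminus L'$. So $\odd(N,w)\ge R_2(k)$, and Observation~\ref{obs:core} applies.
\item If $w\in L_1$, then it comes from a word $\kappa\in C\setminus C'$ of the core. Take a regular transversal of $N$ that links the core. The wires of $M$ then lie on different trails of $N'$. On each of these trails, $w$ has the parity that $\kappa$ has on the wire.
\end{itemize}

Finally, $\dist(L_0,L_2)>p$. Let $O$ be the space of words of $N$ that vanish on the core terminals. Both $L_1$ and $L_2$ are orthogonal to $O$, and no word of $L_0\setminus L_1$ is. Thus $L_0\cap L_2\subseteq L_0\cap L_1$. Equality would give $L_2\subseteq L_0+L_1$ by taking orthogonal complements, and then $L_2\subseteq L_1$ by orthogonality to $O$. This is impossible, as $\nu(L_2)\le B<\nu(L_1)$.

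So $p<\dist(L_0,L_2)\le3t$. By Lemma~\ref{lem:display}, $L_0$ has a $(p+1,b)$-far outcome. It is also an outcome of $L$, contrary to~\eqref{eq:max}.\qed
\end{proof}

\section{The Local Structure Theorem}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}. We first show that a code far from all matchings produces every small graph. For even $d\ge6$, the \emph{switchboard} $\BB_d$ is the following pure network. Take a cycle of $d/2$ crosses, and connect their $d$ remaining half-edges to $d$ terminal edges through a sorting network of crosses. Every permutation of the terminals can then be realized in a minor.

\begin{lemma}\label{lem:universal}
For every $h$ there is $t$ such that the following holds. If a code $D$ of length $d$ has $\tau(D)>t$, then $\BB_d\glue D$ has the system of every $h$-vertex graph as a minor, up to permuting directions.
\end{lemma}
\begin{proof}
Let $M$ be a nearest matching. Recording the parity of each word of $D$ on each wire of $M$ gives a space $W$ of dimension $\tau(D)$. It has no vector of weight two: a corresponding $w\in D$ would give the nearer matching $(M\cap w^\perp)+\langle w\rangle$. So in a generator matrix $[I\,|\,A]$ of $W$, the rows of $A$ are distinct.

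\smallskip\noindent\emph{Claim. If $t$ is large, we can select $h^2$ rows and, for each of them, three sets of columns on which it is odd and the other selected rows are even. All these sets are disjoint.}\smallskip

The column $e_a$ of $I$ is one set for row $a$. A matrix with many distinct rows has, after permutation, a large square submatrix that is an identity, the complement of one, or triangular~\cite{DOOV}. Apply this to $A$, and call the columns of the submatrix $f_a$. In the triangular case, where row $a$ has a one in $f_b$ exactly if $b\le a$, select every fourth row and use $\{f_a,f_{a+1}\}$ and $\{f_{a-1},f_{a+2}\}$.

In the other cases, restrict these rows to the remaining columns of $A$. If many restrictions are distinct, find a second such submatrix, with columns $g_a$, and renumber its rows consecutively. Select every second row and use $\{f_a,f_{a+1}\}$ and $\{g_a,g_{a+1}\}$.

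Otherwise there are many rows such that any two, $a$ and $b$, differ exactly in $e_a,f_a,e_b,f_b$. We show that this is impossible. Lift these rows to words $w_a\in D$. For a word that is even on the four terminals of $e_a$ and $f_a$, let $\pi_a\in\KK$ be its class there modulo the all-one vector, with $\sz$ the class of a wire of $M$. For distinct $a,b,c$, the values $\pi_a(w_b+w_c)$, $\pi_b(w_a+w_c)$, $\pi_c(w_a+w_b)$ lie in $\{0,\sz\}$. They sum to zero, since $\ip{w_a+w_b}{w_a+w_c}=0$. By Ramsey's theorem, some four rows have the same three values on all increasing triples. By linearity the first and last values are zero, and hence all are.

Fix such a triple and let $M'$ rematch the four terminals of $a$ according to $\pi_a(w_a+w_b)$, and likewise for $b$ and $c$. Then $M'$ contains $w_a+w_b$ and $w_a+w_c$. On $D\cap M$ the maps $\pi_a,\pi_b,\pi_c$ agree by orthogonality, so $M'$ also contains a subspace of $D\cap M$ of codimension at most one. Thus $M'$ is nearer to $D$ than $M$. This proves the claim.

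\smallskip
Call the selected rows $y_{ij}$ and their sets $S^1_{ij},S^2_{ij},S^3_{ij}$, for $1\le i,j\le h$. Partition the wires of $M$ into the following \emph{bundles}:
\begin{itemize}[nosep]
\item \emph{constraints}: $S^1_{ij}\cup S^2_{i,j+1}$ for $j<h$, and $\{e_a\}$ for each unselected row $a$;
\item \emph{outputs} $S^3_{ii}$, and \emph{switches} $S^3_{ij}\cup S^3_{ji}$ for $i<j$;
\item each remaining wire by itself.
\end{itemize}
The vectors of $W$ that are even on all constraints are spanned by the $x_i=\sum_jy_{ij}$. Among outputs and switches, $x_i$ is odd on those involving $i$. In particular, only the zero vector is even on all bundles.

Use $\BB_d$ to chain the wires of each bundle into a loop at its own cross of the cycle, and remove all other crosses. Consider a word of the result with entries in $\{0,\sz\}$. It comes from a word of $D$ that is even on every bundle, hence lies in $M$, and hence is constant on every bundle. So these words correspond exactly to the sets of bundles orthogonal to $W$. Dually, the patterns of entries outside $\{0,\sz\}$ in arbitrary words are the parity patterns of $W$ on the bundles.

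Choose $\sz$ at the constraints. The patterns are now spanned by the $x_i$. So each remaining bundle that is not an output has a word with $\sz$ there and at the outputs $i$ for which $x_i$ is odd on it. Choose $\sx$ or $\sy$ at all these bundles. Adding these words makes any word compatible, so the minor on the outputs is $L_{A'}$ for some matrix $A'$. Changing the choice at the switch $ij$ changes $A'_{ij}$, $A'_{ji}$ and no other off-diagonal entry. Hence every graph occurs.\qed
\end{proof}

The pure network on the toroidal grid represents $T_n$~\cite{Bouchet}. We need that it has no balanced cut of low rank.

\begin{lemma}\label{lem:torus}
Let $n\ge5$ and let $U$ be a set of sites of $T_n$. Then $U$ or its complement has at most $(13\lambda(U))^2$ elements.
\end{lemma}
\begin{proof}
Every face of the grid is a word. The projections of two faces to $U$ have product $1$ exactly when they share an edge leaving $U$. So $\lambda(U)$ is at least the rank of the adjacency matrix of a graph with $\delta(U)$ edges and maximum degree four. This graph has an induced matching of size at least $\delta(U)/25$, so $\delta(U)\le13\lambda(U)$. If $\delta(U)<n$, all uncut rows and columns lie on one side, and the other side has at most $\delta(U)^2$ vertices. For $\delta(U)\ge n$ this bound is trivial.\qed
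\end{proof}

We next attach a switchboard to a given region. Fix $s$. Let $L$ have no terminals and have $T_n$ as a minor on $\Omega$. Call a region \emph{small} if it contains less than half of $\Omega$. Let $N$ be a normal network within distance $s$ of $L$, all of whose nodes are small. By Lemma~\ref{lem:torus},
\begin{equation}\label{eq:unbreak}
\text{one side of every $j$-edge-cut of $N$ has at most $(13(j+2s))^2$ sites of $\Omega$.}
\end{equation}
For large $n$, the union of two small regions with bounded boundary is therefore small.

\begin{lemma}\label{lem:board}
For all $s,k,R$ there is $R^*$ such that the following holds for large $n$. Let $X$ be a small region with $\delta(X)=k$, which is minimum among its small supersets. Let $W$ be a space of vectors of dimension at most $s$, no nonzero member of which is confined to a small region with $\delta\le R^*$. Then a transversal $m$ outside $X$ turns $N-X$ into $\BB_d\glue N^\circ$, with $N^\circ$ flat, so that:
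\begin{enumerate}[label=(\alph*),nosep]
\item all cycles of $\BB_d$ are even for all $w\in W$;
\item for each nonzero $w\in W$, some full regular transversal of $N^\circ$ has $R$ trails with both ends at $\BB_d$ that are odd when closed up through $\BB_d$;
\item some outcome of $N^\circ$ matches all $k$ edges of $X$ to $\BB_d$;
\item $m$ is regular for $(N-X)\glue P$, for every core $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j=6(R+k)$ and fix an even $d>j^2+j+6$. We choose a block size $q$, then $c$, then $R^*$ and the size of a toroidal grid $J$, and finally $n$, each large in terms of the earlier constants.

\smallskip\noindent\emph{Finding tori.}
Apply to $N$ the transversal that gives $T_n$ in $L$, and suppress the nodes without sites. We get a multigraph immersed in $N$, with even degrees at most six, in which every node meets $\Omega$. It also satisfies~\eqref{eq:unbreak}, so it has large treewidth. By Theorem~\ref{thm:immersion} it immerses many disjoint copies of $J$. Boundedly many meet $X$, so we can keep $2^s$ copies that avoid $X$.

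Replace the nodes of $N-X$ by the crosses and triangles of Lemma~\ref{lem:node}, obtaining a pure network $F$. The immersions carry over, since a triangle can join any two of its edges and lead the other four to one cross. For each copy of $J$, let $N_J$ arise from $N-X$ by making this replacement only at its branch nodes and deleting its branch crosses. Then $N_J$ is normal. Indeed, a connected region with $\delta=2$ that splits a triangle would give a loop of $N$, or would force a trail of the immersion back to its own branch cross.

Choose a full regular \emph{base} transversal of $N_J$ that extends the one defining $F$ and whose outcome contains the edges of $J$. Express each $w$ at the branch crosses by marks on half-edges. This signs $J$. Switch so that the number of odd edges is minimum.

Suppose that some nonzero $w$ has $\odd(N_J,w)<54c$ for two copies. Lemma~\ref{lem:confine} and Observation~\ref{obs:pull} give regions $Y_1,Y_2$ of $N-X$ with bounded boundary. Each contains all twisted nodes outside $X$ and the branch nodes of its copy. The two sets of branch nodes are disjoint, so $w$ is confined to $X\cup Y_1\cup Y_2$. Each $Y_i$ misses almost all branch nodes of its copy, so it is small. This contradicts the choice of $R^*$. Hence we can fix a copy with $\odd(N_J,w)\ge54c$ for all nonzero $w\in W$.

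\smallskip\noindent\emph{Reserving trails.}
For each nonzero $w$, Lemma~\ref{lem:localize} gives a transversal $m_w$ of $N_J$ with $c$ odd trails that loses at most $6c$ base trails. Reserve the lost trails.

Add $X$ to $F$ as a single vertex. For any bounded set $U\subseteq V(J)$, there are $k$ edge-disjoint paths from $X$ to $V(J)\setminus U$. Otherwise, moving split triangles to their majority side would turn a smaller cut into a small superset of $X$ with smaller boundary. Identify $V(J)\setminus U$ into a root, make all edges even, and put $k/2$ odd loops at $X$. Lemma~\ref{lem:reroute} then shows that the paths can be chosen within boundedly many base trails. Do this $k^2+1$ times, each time letting $U$ consist of all earlier ends. Reserve the base trails used.

\smallskip\noindent\emph{Building the switchboard.}
Choose a $q\times q$ block $Q$ of $J$ incident with no reserved trail. Color each vertex of $Q$ by the parities, for all $w\in W$, of the rectangle between it and a fixed corner. By the bipartite Ramsey theorem there are many interior rows and columns, no two adjacent, whose crossings have the same color. All cycles in the subgrid they form are even. Draw $\BB_d$ in this subgrid, letting its terminal edges leave $Q$ along distinct selected columns. The unselected lines remain intact, and every unused edge is attached to one of them. So the unused edges split into trails with both ends leaving $Q$.

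Let $m$ consist of these choices in $Q$, the replacements at the branch nodes, and the base directions at all sites on base trails incident with $Q$. These trails become wires, and every $m_w$ agrees with $m$ there. We obtain $\BB_d\glue N^\circ$, and (a) holds. Looking at intact rows and columns shows that after deleting at most $i\le j$ edges from $J-Q$, one component contains all but $i^2$ vertices. More than $i$ terminal edges of $\BB_d$ lead to this component.

\smallskip\noindent\emph{Verification.}
Suppose that a cut of fewer than $k$ edges separates $X$ from $\BB_d$ in what remains of $F$. Then the side of $X$ contains at most $k^2$ vertices of $J-Q$. It misses all ends of one of the $k^2+1$ path systems, a contradiction. Menger's theorem gives (c).

For (d), take a labeling whose word lies in $m$. On $N_J$ it is a sum of base trails, and it is constant on the edges of $J$, since $J$ stays connected after the splittings in $Q$. Adding the all-one labeling if necessary, we make this constant zero. By (c), the labeling then vanishes on the edges of $X$. Its word is zero because the base transversal and the replacements are regular.

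Suppose (b) fails for $w$. Using (a), we represent $w$ by a vector on $N^\circ$, and then $\odd(N^\circ,w)<R+k$. Take a normal network for the remaining minor of $N_J$ and add the crosses of $J-Q$. After suppressing wires, this is a normal network for $N^\circ$, since $J-Q$ is 3-edge-connected. So $w$ is confined to a region $Y$ with $\delta(Y)\le j$.

Delete from $J-Q$ the edges whose base trails cross the boundary of $Y$. The large component $J_0$ lies outside $Y$, so all its cycles are even. Switch to make its edges even. Then $J$ has at most $\beta=4(q^2+j^2)+j$ odd edges. This signing and the minimum one differ on a cut of at most $2\beta$ edges, hence by switching at most $4\beta^2$ vertices. A trail of $m_w$ that avoids $Y$ and has both ends in $J_0$ can be closed up through $J_0$, so it is even in the new signing. Thus each of the $c$ odd trails of $m_w$ crosses the boundary of $Y$, or ends at $X$, outside $J_0$, or at a switched vertex. This gives $c\le j+k+\beta+16\beta^2$, contrary to the choice of $c$.\qed
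\end{proof}

\begin{proof}[of Theorem~\ref{thm:local}]
Take $t$ from Lemma~\ref{lem:universal} for $h=|V(H)|$. Put $p_0=t+\phi(2t)$ and $s=p_0+1$, and let $n$ be large. We show by induction on $|V(G)|$ that $L=L_G$ is within distance $p_0$ of a thin network with small nodes. If $V(G)=\Omega$, take the toroidal grid. Otherwise remove one site outside $\Omega$ while keeping $T_n$. Induction and Lemma~\ref{lem:basic}(b) give a normal network $N$ with small nodes within distance $s$ of $L$.

Run the procedure in the proof of Lemma~\ref{lem:split}, using only small regions. As the threshold, use the number $R^*$ of Lemma~\ref{lem:board} for $s$, $k$ and $R(s,k,0)$. We obtain a small region $X$ with bounded $k=\delta(X)$, which is minimum among its small supersets. We also obtain $L'=(N-X)\glue P$ with $p'=\dist(L,L')\le s$. No word of $L\setminus L'$ is confined to a small region with $\delta\le R^*$.

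Apply Lemma~\ref{lem:board} to a complement of $L\cap L'$ in $L$. By (b), (d) and Lemma~\ref{lem:persist}, $L/m$ has distance $p'$ from $L'/m=\BB_d\glue N^\circ\glue P$. By (a) it contains all cycles of $\BB_d$, so Lemma~\ref{lem:factor} gives $L/m=\BB_d\glue L^\circ$. The system $\BB_d$ identifies the projections of its words to its sites, modulo its cycles, with the even terminal vectors modulo the all-one vector. This identification is an isometry. Hence $L^\circ$ has distance $p'$ from $N^\circ\glue P$, and by (b) it satisfies the hypothesis of Lemma~\ref{lem:display}.

Since $G$ excludes $H$, every outcome of $L^\circ$ has $\tau\le t$. One of them is $(p',0)$-far, so $p'\le t$. By (c), every outcome of $P$, together with wires, is an outcome of $N^\circ\glue P$. So it has $\tau\le t+p'\le2t$. By Theorems~\ref{thm:stable} and~\ref{thm:flat}, $P$ is within distance $\phi(2t)$ of a thin network. Its nodes are small because $X$ is small. Substituting it for $P$ completes the induction.

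By Lemma~\ref{lem:basic}(c), we now have a normal network with small nodes and system $L_A$, where $A+A_G$ has rank at most $p=2p_0$. It remains to show that $A$ is circular for the partition into nodes. The all-$\sz$ transversal is regular. By Lemma~\ref{lem:node}, a closed trail using some but not all passes of a node would give a nonzero word in this transversal. So each component with edges is a single closed trail. Lay these trails out on disjoint arcs of a circle, with one point for each pass. Give each site the chord between the two passes on which it lies, if there are any.

The word of $L_A$ belonging to a site $u$ is odd on exactly these two passes of its node. Its labeling can be taken to be $1$ exactly on the edges of one arc between them, and $0$ on all edges if $u$ has no chord. At a site $v$ of another node, the coefficient of $\sz$ is therefore the number of passes of $v$ on this arc. It is odd exactly when the chords cross.\qed
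\end{proof}

\section{The Global Theorem and Applications}\label{sec:global}

To apply Theorem~\ref{thm:local} recursively, we need a copy of $T_n$ that is well connected to a given cut. Call a vertex set \emph{titanic} if it is not the union of three subsets of smaller cut-rank. The proof of the next lemma adapts an argument of Geelen, Gerards, Robertson and Whittle~\cite{GGRW}.

\begin{lemma}\label{lem:titanic}
Let $Y$ be titanic. Suppose that no vertex of $Y$ can be removed, in any direction, so that $Y$ stays titanic with the same cut-rank. Then every $U\subseteq Y$ has $|U|<6^{\rho(U)}$.
\end{lemma}
\begin{proof}
We first show that the same hypothesis holds for each titanic $U\subseteq Y$. Suppose a removal leaves a titanic set $U'$ of the same cut-rank. The words supported outside $U$ do not change. So neither do the cut-ranks of sets containing $U$ or disjoint from it. For any $Z$, one of $U'\cap Z$ and $U'\setminus Z$ has cut-rank at least $\rho(U')$. By submodularity, respectively $Z\cup U'$ or $Z\setminus U'$ has cut-rank at most $\rho(Z)$. Among three sets covering $U'$, at least one is of the first kind. So a cover of the rest of $Y$ by three subsets of smaller cut-rank would give such a cover of $Y$ before the removal. Thus $Y$ stays titanic, a contradiction.

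Now use induction on $j=\rho(U)$. For $j=0$ the above shows that $U$ is empty. Let $j>0$ and $g=6^{j-1}-1$. If $U$ is not titanic, then $|U|\le3g$. Otherwise take $v\in U$. If $\rho(U-v)<j$, then $|U|\le g+1$. If not, two directions at $v$ preserve the cut-rank, by~\eqref{eq:bc}. In each of the two minors, $U-v$ is covered by three subsets of cut-rank less than $j$. Let $Z$ and $Z'$ be largest sets in these two covers. Apply~\eqref{eq:bc} to $Z$ and $Z'$, and to $Z$ and the complement of $Z'$. This gives
\[\rho(Z\cap Z')+\rho(Z\cup Z'\cup\{v\})<2j,\qquad\rho(Z\setminus Z')+\rho(Z'\setminus Z)<2j.\]
By induction $|Z\cap Z'|\le g$, and one of the differences has size at most $g$. Hence $|U|\le6g+1<6^j$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:global}]
Let $G$ exclude $H$. Take $p$ from Theorem~\ref{thm:local} and put $r=p+2$. Choose $n$ large enough for that theorem and with $n^2/2>r+6^{2r}$. Choose a multiple $\theta>2r$ of six such that rank-width at least $\theta/3$ forces $T_n$ as a vertex-minor. We properly partition each $Y$ with $|Y|\ge2$ and $\rho(Y)\le\theta$ into sets of cut-rank at most $\theta$, with a perturbation of rank at most $3\theta$. Recursion from $V(G)$ then gives $\crw(G)\le3\theta$.

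If $\rho(Y)<\theta$, split off one vertex. If $Y$ is not titanic, cover it by three subsets of smaller cut-rank. They can be made disjoint, since $\rho(U\setminus U')+\rho(U'\setminus U)\le\rho(U)+\rho(U')$. In both cases the edges between the parts form a matrix of rank at most $3\theta$.

So let $Y$ be titanic with $\rho(Y)=\theta$. Let $Z$ be a set of $\theta$ outside vertices whose columns span the cut, and put $G_0=G[Y\cup Z]$. Subsets of $Y$ have the same cut-rank in $G_0$ as in $G$. Remove vertices of $Y$ until Lemma~\ref{lem:titanic} applies, obtaining a vertex-minor $G_1$ on $Y_1\cup Z$. Each subset of $Z$ has cut-rank equal to its size.

Consider $U$ in $G_1$ with $|U\cap Z|\le\theta/2$ and $\rho(U)<\theta/2$. Then $\rho(U\cap Y_1)\le\rho(U)+|U\cap Z|<\theta$, so $\rho(Y_1\setminus U)\ge\theta$. Submodularity gives $|U\cap Z|=\rho(U\setminus Y_1)\le\rho(U)$. By Lemma~\ref{lem:titanic}, also $|U|\le\rho(U)+6^{2\rho(U)}$. Every rank-decomposition has a cut with at least a third of $Z$ on each side, so the first bound gives $\rw(G_1)\ge\theta/3$. Hence $G_1$ has $T_n$ as a vertex-minor on some set $\Omega$.

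Apply Theorem~\ref{thm:local} to $G_0$ and $\Omega$. Each part $V_i$ has cut-rank at most $r$, and its complement contains more than $n^2/2$ vertices of $G_1$. By the second bound, this complement contains more than half of $Z$. So $\rho(V_i\cap Y)\le r+\theta/2<\theta$, and the sets $V_i\cap Y$ form the required partition.

For the converse, note that being $\PP$-circular is preserved by local complementation at a vertex $v$. If $v$ has a chord, reverse the open arc under it that avoids the third point of its part. Then add this chord, as a pair of points modulo two, to the chords of the neighbors of $v$ in that part.

Let $\crw(G)\le k$, and let $H$ be a vertex-minor of $G$ with $h\ge2$ vertices. Take a deepest node of the decomposition whose set $Y$ contains more than half of $V(H)$. Let $\PP$ consist of its children and $V(G)\setminus Y$. Then $A_G$ is within rank $3k$ of a $\PP$-circular matrix. Pass to minors of both systems and apply Lemma~\ref{lem:basic}(c). We find that $A_H$ is within rank $6k$ of a matrix that is circular for a partition with parts of size at most $h/2$. Some union of parts has between $h/4$ and $3h/4$ vertices. This cut and its matrix, which has at least $3h^2/16$ entries, are described by $O(h\log h+kh)$ bits. For large $h$, almost no graph $H$ has such a cut.\qed
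\end{proof}

A graph is \emph{$k$-rank-connected} if it has at least $2k$ vertices and $\rho(U)\ge\min(|U|,|V(G)\setminus U|,k)$ for all $U$. A \emph{rank-$p$ perturbation} adds a symmetric matrix of rank at most $p$ to the adjacency matrix and clears the diagonal. The following is Geelen's weak structural conjecture~\cite{Thesis}.

\begin{corollary}
For every $H$ there are $k$ and $p'$ such that every $k$-rank-connected graph excluding $H$ is a rank-$p'$ perturbation of a circle graph.
\end{corollary}
\begin{proof}
Such a graph has rank-width at least $2k/3$, so Theorem~\ref{thm:local} applies for large $k$. Each part has cut-rank at most $p+2$ and a large complement, so it has at most $p+2$ vertices. Call a part good if it has one vertex with a chord, or two vertices with different chords. In the circular matrix, every other part meets the rest in rank less than its size. The union $U$ of $p+1$ such parts would have $\rho(U)<|U|\le k$. So at most $p(p+2)$ vertices lie outside good parts.

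Pull shared endpoints apart, realizing the correct adjacency within each good part, and give short new chords to the vertices without one. A further perturbation of rank at most $p(p+2)$ corrects the remaining parts.\qed
\end{proof}

A class is \emph{polynomially $\chi$-bounded} if the chromatic number of all induced subgraphs of its members is bounded by a polynomial in their clique number.

\begin{corollary}
For every $H$, the graphs excluding $H$ are polynomially $\chi$-bounded.
\end{corollary}
\begin{proof}
Consider rooted trees on $V(G)$ in which the leaf set below each node has cut-rank at most $k$. The \emph{piece} at a node is the graph formed by the edges between different children. Bonamy and Pilipczuk~\cite{BP} proved that the graphs having such a tree, with all pieces in a fixed hereditary polynomially $\chi$-bounded class, are polynomially $\chi$-bounded.

Take a circle decomposition of width $k$. Split the vertices of a piece into at most $2^{k+1}$ classes, by their row in the perturbation and by whether they have a chord. The perturbation is constant within each class. The chords of one part can be pulled apart so that none cross, or so that all cross. Hence each class induces a circle graph or the complement of one. Both kinds are polynomially $\chi$-bounded~\cite{DM,Kostochka}.\qed
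\end{proof}

\section{Conclusion}

We have shown that in a class excluding a vertex-minor, all high rank-width comes from circle graphs, up to parts attached along cuts of rank two and perturbations of bounded rank (Theorem~\ref{thm:local}). The resulting hybrid parameter characterizes these classes (Theorem~\ref{thm:global}).

Our results are structural. We give no explicit bounds and no algorithm for finding a circle decomposition. Such an algorithm is the natural next step towards Geelen's conjecture that \textsc{Maximum Clique} is polynomial-time solvable on every proper vertex-minor-closed class (see~\cite{Thesis}), and towards testing for a fixed vertex-minor~\cite{BGMMW}. We leave both problems open.

\end{document}
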